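# Nonlinear inviscid damping for non-monotone shear flows: prescribed final states and instability in the energy norm

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth solutions of the two-dimensional Euler equations, on the torus and in the periodic channel, that converge by phase mixing to non-monotone shear flows. The asymptotic vorticity profile can be prescribed in a dense subspace of the zero-average profiles and need not be small. The result covers the Kolmogorov flow on every rectangular torus where it is spectrally stable, and the Poiseuille flow for every period. For perturbations of short period it covers every non-constant analytic shear flow, with critical points of any order. Reversing time, we prove that every non-constant analytic shear flow is nonlinearly unstable in the energy norm, among smooth unforced solutions with the same energy and momentum.

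## 1. Introduction

Let $J$ be the circle $\mathbb R/2\pi\mathbb Z$ or the interval $[0,1]$. For $k>0$ we consider the Euler equations
$$\partial_tu+u\cdot\nabla u+\nabla p=0,\qquad \operatorname{div}u=0\qquad\text{on }(\mathbb R/\tfrac{2\pi}{k}\mathbb Z)\times J,$$
with $u_2=0$ on the walls if $J=[0,1]$. Throughout, $U$ is non-constant and real-analytic on $J$, endpoints included, and $\mathbf U=(U(y),0)$.

### Previous results

Latushkin, Li and Stanislavova [14] showed that the Euler operator linearized at a sinusoidal (Kolmogorov) shear flow has essential spectrum $i\mathbb R$ and finitely many eigenvalues off that axis. The nonlinear effect of such eigenvalues is now well understood. This paper concerns the nonlinear dynamics produced by the essential spectrum.

*Inviscid damping.* Nonlinear damping was proved near Couette flow by Bedrossian and Masmoudi [3], and near stable monotone shear flows by Ionescu and Jia [13] and Masmoudi and Zhao [16]. He, Iyer and Zhao [11] recently treated perturbations of Couette flow that reach the walls, and they record that the non-monotone case is open. For flows with critical points, the existing theory of damping by mixing is linear [4, 12, 18, 19]. (In the infinite channel there is a different mechanism, escape of vorticity to infinity [10].)

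*Instability in the energy norm.* An unstable eigenvalue implies nonlinear instability in $L^2$ [2, 9, 15]. Essential spectrum off the imaginary axis gives instability in high Sobolev norms [8]. Shnirelman [17] argued that every nontrivial parallel flow should be unstable in $L^2$, even those that are stable in Arnold's vorticity norm [1], and proved a version in which a small external force is allowed. Without force, time reversal of [3, 13, 16] gives such an instability for the monotone flows that arise there as limits.

### New results

Let $H=H^1(J)$ on the circle and $H=H^1_0(J)$ on the interval. The Rayleigh operator is
$$R_{l,c}=-\partial_y^2+l^2+\frac{U''}{U-c}:\ H\to H^*.$$
We call $(U,k)$ *polynomially stable* if there are $C,m$ such that
$$\|\psi\|_H\le C\big(|l|+|\operatorname{Im}c|^{-1}\big)^m\|R_{l,c}\psi\|_{H^*}\qquad(l\in k\mathbb Z\setminus\{0\},\ c\in\mathbb C\setminus\mathbb R).\tag{P}$$
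This is a quantitative form of spectral stability that allows embedded eigenvalues.

**Theorem A.** *Let $(U,k)$ be polynomially stable. There is $a_0>1$ with the following property. Let $F(x,y)$ be a real function of Gevrey order less than $a_0$, with zero average in $x$, whose support avoids the walls and the lines $\{U'=0\}$. Then there is a smooth global Euler solution $u$ such that, for $t\ge1$ and every $j$,*
$$\big\|(\operatorname{curl}u+U')(t,x+tU(y),y)-F(x,y)\big\|_{H^j}\le C_j\,t^{-1}.$$
*Moreover, with $G=(\partial_x^{-1}F)(x-tU(y),y)$, we have uniformly in space*
$$u_1-U=\frac{G}{tU'}+O(t^{-2}),\qquad u_2=\frac{G}{t^2U'^2}+O(t^{-3}),\qquad |\nabla(u-\mathbf U)|\le\|F\|_\infty+O(t^{-1}).$$

The allowed profiles $F$ form a dense subspace of the $L^2$ functions with zero $x$-average.

**Proposition B.** *Condition (P) holds in each of the following cases.*

1. *$U$ is arbitrary and $k\ge k_0(U)$.*
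2. *$J$ is the circle, $U=\cos y$ and $k\ge1$.*
3. *$J=[0,1]$, $k>0$, and $U''$ vanishes nowhere (as for Poiseuille flow) or identically.*

**Theorem C.** *Let $U$ be any non-constant analytic profile, and let $k>0$ and $\eta>0$. There are $\delta,C>0$ such that for every $\varepsilon\in(0,1)$ some smooth Euler solution, with the same energy and momentum as $\mathbf U$, satisfies*
$$\|u(0)-\mathbf U\|_{L^\infty}\le\varepsilon,\qquad\|\nabla(u(0)-\mathbf U)\|_{L^\infty}\le\eta,\qquad\sup_{0\le t\le C/\varepsilon}\|u_2(t)\|_{L^2}\ge\delta .$$

The data tend to $\mathbf U$ in $C^\alpha$ and $H^\alpha$ for every $\alpha<1$, while the solutions move a fixed $L^2$ distance away from all flows $(V(y),0)$. So the unforced form of Shnirelman's assertion holds for all analytic parallel flows. It also follows that the $H^1$ norm in Arnold's theorem cannot be lowered to any $H^\alpha$ with $0\le\alpha<1$.

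The flows of [14], with wave vector $\mathbf p\in\mathbb Z^2\setminus\{0\}$, are covered by both theorems. Up to amplitude and translation, they are pullbacks of $\cos y$ on the square torus by the conformal covering $X\mapsto(\mathbf p^\perp\cdot X,\mathbf p\cdot X)$.

In Theorem A the vorticity converges weakly to $-U'$, while the enstrophy equals $\|U'\|_2^2+\|F\|_2^2$. For $F\ne0$ the vorticity orbit is therefore not precompact in $L^2$. Šverák conjectured that this behaviour is generic (see [7]). We know of no earlier smooth example on the flat torus.

We do not prove damping for an open set of initial data. On the square torus that statement is false, because non-parallel steady states accumulate at the Kolmogorov flow [6]. We also make no uniqueness claim in Theorem A.

### Method

A Gevrey series in $1/t$ gives an approximate solution with error $e^{-ct^s}$, $s<1$, supported away from the critical lines. The exact solution cannot keep this support, because the term $U''u_2$ creates vorticity everywhere. The error is also too large for Gronwall's inequality, which loses $e^{Ct}$.

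We improve the error to $T^{-T/20}$ on time windows $[T^{1-\beta},2T]$, using two devices.

- A family of norms in the complex domain encodes both the oscillation of the solution on the support of $F$ and its smallness elsewhere. With these norms, (P) is all we need to know about the critical lines.
- We estimate the nonlinearity in two ways: as a Poisson bracket for the vorticity, and as a Reynolds stress for the stream function. This removes the need to analyse echoes.

Prescribing the final state follows Caglioti and Maffei [5] for the Vlasov–Poisson system. Combining an accurate approximate solution with a crude energy estimate is Grenier's idea [9]. The compactness argument in Section 2 is modelled on [18]. Nagumo norms, analytic smoothing, and iteration with a shrinking radius of analyticity are classical.

## 2. The equation and the linearized group

Write $u=\mathbf U+\nabla^\perp\psi$ with $\nabla^\perp=(-\partial_y,\partial_x)$, and set $\{f,g\}=f_xg_y-f_yg_x$. A *stream function* is always assumed to vanish on the walls, if there are any. We expand $g=\sum_{l\in k\mathbb Z}g_l(y)e^{ilx}$. Let $\Delta_l=\partial_y^2-l^2$, and for $l\neq0$ let $\Delta_l^{-1}$ be its periodic or Dirichlet inverse.

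With $Q=\psi_x\psi_y$ and $\tilde Q=\psi_x^2-\psi_y^2$ we have
$$\{\psi,\Delta\psi\}=(\partial_y^2-\partial_x^2)Q+\partial_x\partial_y\tilde Q .$$
Define a linear operator $A$ and a symmetric bilinear operator $B$ by
$$(A\psi)_l=ilA_l\psi_l,\qquad A_lg=Ug-2\Delta_l^{-1}\partial_y(U'g),$$
$$B(\psi,\psi)_l=Q_l+2l^2\Delta_l^{-1}Q_l+il\Delta_l^{-1}\partial_y\tilde Q_l\tag{2.1}$$
for $l\ne0$, and by $(A\psi)_0=0$, $B(\psi,\psi)_0=Q_0$. Put $\mathcal E(\psi)=\partial_t\psi+A\psi+B(\psi,\psi)$. Then
$$\Delta\mathcal E(\psi)=\partial_t\Delta\psi+U\partial_x\Delta\psi-U''\partial_x\psi+\{\psi,\Delta\psi\}.\tag{2.2}$$
Comparing curls and $x$-averages shows that $u$ solves the Euler equations with force $\nabla^\perp\mathcal E(\psi)$.

**Lemma 2.1.** *If (P) holds, there is $m'$ such that, for all $l\ne0$ and $\tau\in\mathbb R$,*
$$\|e^{il\tau A_l}\|_{L^2\to L^2}\le C(1+|l|)^{m'}(1+|\tau|)^{m'}.$$

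*Proof.* The $A_l$ are uniformly bounded on $L^2$. For nonreal $c$, both $A_l-c$ and $R_{l,c}$ are Fredholm of index zero. The equation $(A_l-c)\psi=g$ is solved by
$$\psi=\frac g{U-c}-R_{l,c}^{-1}\Big[\frac2{U-c}\,\partial_y\Big(\frac{U'g}{U-c}\Big)\Big].$$
So $\|(A_l-c)^{-1}\|$ is bounded by a polynomial in $|l|$ and $|\operatorname{Im}c|^{-1}$. Now apply Cauchy's formula on a rectangle of fixed width around the spectrum, with height $(1+|l\tau|)^{-1}$. ∎

**Proof of Proposition B, cases 2 and 3.** If $U''=0$, or if $|c|$ is large, then $R_{l,c}$ is coercive. Otherwise let $c$ be bounded and put $\epsilon=\operatorname{Im}c$. In case 3,
$$|\operatorname{Im}\langle R_{l,c}\psi,\psi\rangle|=|\epsilon|\int\frac{|U''||\psi|^2}{|U-c|^2}.$$
In case 2 we have $U''/(U-c)=-1-c/(U-c)$, so
$$\operatorname{Im}\big(\bar c\,\langle R_{l,c}\psi,\psi\rangle\big)=-\epsilon\Big(\|\psi'\|_2^2+(l^2-1)\|\psi\|_2^2+|c|^2\int\frac{|\psi|^2}{|U-c|^2}\Big).$$
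In both cases $\|\psi\|_2^2\le C|\epsilon|^{-3}|\langle R_{l,c}\psi,\psi\rangle|$. Also $\|\psi'\|_2^2\le|\langle R_{l,c}\psi,\psi\rangle|+C|\epsilon|^{-1}\|\psi\|_2^2$. Together these give (P).

**Case 1.** Let $\|\psi\|_l^2=\|\psi'\|_2^2+l^2\|\psi\|_2^2$, with dual norm $\|\cdot\|_{l,*}$. We show that $\|\psi\|_l\le C\|R_{l,c}\psi\|_{l,*}$ for all large $|l|$ and all nonreal $c$. If this fails, there are $l_j\to\infty$, nonreal $c_j$, and $\psi_j$ with $\|\psi_j\|_{l_j}=1$ and $\|R_{l_j,c_j}\psi_j\|_{l_j,*}\to0$.

In these norms, the commutator of $R_{l,c}$ with a fixed cutoff is $O(1/l)$. By a finite partition of unity, we may assume that all $\psi_j$ are supported in one small interval $J_0$ around a point, which we take as the origin. At a wall, $J_0$ is one-sided, and after a reflection it lies in $y\ge0$. The operator is unchanged by a real affine change of $(U,c)$. So we may assume $U=y^n+O(y^{n+1})$, with $U'\ne0$ on $\bar J_0\setminus\{0\}$. If $n\ge2$, we may also assume that $U/y^n$ and $U''/(n(n-1)y^{n-2})$ lie in $[\frac12,2]$ on $J_0$.

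Where $U'\neq0$,
$$\frac{U''}{U-c}=\frac{U''}{U'}\,\partial_y\log(U-c).\tag{2.3}$$
Suppose that $n=1$, or that $c_j$ stays away from $0$. Then (2.3) shows that the potentials have primitives bounded in $L^4(J_0)$. Hence
$$\Big|\int\frac{U''|\psi_j|^2}{U-c_j}\Big|\le C\|\psi_j'\|_2\|\psi_j\|_4\to0,$$
which contradicts $\langle R_{l_j,c_j}\psi_j,\psi_j\rangle\to0$.

So we may assume $n\ge2$ and $c_j\to0$. Rescale by
$$d_j=|c_j|^{1/n},\qquad\lambda_j=l_jd_j,\qquad\phi_j(\xi)=d_j^{-1/2}\psi_j(d_j\xi),\qquad V_j(\xi)=\frac{d_j^2U''(d_j\xi)}{U(d_j\xi)-c_j}.$$
There is a fixed $\xi_0$ such that $\operatorname{Re}V_j\ge C^{-1}\xi^{-2}$ for $|\xi|\ge\xi_0$ in $J_0/d_j$. On $|\xi|\le2\xi_0$, the $V_j$ have primitives bounded in $L^4$, by the rescaled form of (2.3). Therefore
$$\|\phi_j\|_{\lambda_j}^2+\int\frac{|\phi_j|^2}{1+\xi^2}\le C\big|\langle(-\partial_\xi^2+\lambda_j^2+V_j)\phi_j,\phi_j\rangle\big|+C\int_{|\xi|\le2\xi_0}|\phi_j|^2 .$$
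The left side is at least $1$. Renormalize it to equal $1$. The first term on the right still tends to zero, so the last integral is bounded below. In particular $\lambda_j$ is bounded.

Along a subsequence, $\lambda_j\to\lambda$, $c_j/|c_j|\to\gamma$, the sign of $\operatorname{Im}c_j$ is constant, and $\phi_j\to\phi\ne0$ weakly in $H^1_{\rm loc}$. The functions $\phi'$, $\lambda\phi$ and $\phi/(1+|\xi|)$ are in $L^2$, and
$$-\phi''+\lambda^2\phi+V\phi=0,\qquad V=\frac{n(n-1)\xi^{n-2}}{\xi^n-\gamma}.$$
This holds on the line, or on the half-line with $\phi(0)=0$. For real $\gamma$, $V$ means the boundary value at $\gamma\pm i0$; the limit is justified because the primitives of $V_j$ converge in $L^2_{\rm loc}$. Testing with $\bar\phi$, cut off at infinity, gives
$$\int|\phi'|^2+\lambda^2|\phi|^2+V|\phi|^2=0.\tag{2.4}$$
We show that $\phi=0$ in each possible case.

- Suppose $\gamma$ is not real. The imaginary part of (2.4) gives $\int\xi^{n-2}|\phi|^2|\xi^n-\gamma|^{-2}=0$. The real part then gives $\int\xi^{2n-2}|\phi|^2|\xi^n-\gamma|^{-2}\le0$, so $\phi=0$.
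- Suppose $\gamma=\pm1$ and $\xi^n=\gamma$ has no root in the domain. Then $V>0$ almost everywhere, so $\phi=0$.
- Otherwise there is one root, or there are two with the same value of $\xi^{n-2}$. Then $\operatorname{Im}V$ is a sum of point masses of one sign at the roots, so $\phi$ vanishes there. By Hardy's inequality $V\phi\in L^2_{\rm loc}$, so $\phi\in C^1$. On the half-line going outward from a root we have $V>0$, and testing on it gives $\phi=0$ there. Thus $\phi=\phi'=0$ at each root. The poles of $V$ are simple, so Gronwall's inequality for $\phi'$ gives $\phi=0$ everywhere.

This contradiction completes the proof. ∎

From now on we assume (P), and we fix
$$m_1=5m'+4,\qquad\beta=\frac1{100(m_1+1)},\qquad s=1-\frac\beta2,\qquad a_0=\frac1s .$$
Let $F$ be as in Theorem A, and let $K\subset J$ be the projection of its support. The letters $c,C$ now denote positive constants depending on $U$, $k$ and $F$.

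## 3. An approximate solution

For a function $g(t,z,y)$, write $g^\flat(t,x,y)=g(t,x-tU(y),y)$, and let $\langle g\rangle$ be its average in $z$. If $\psi=\phi^\flat$, then $\Delta\psi=f^\flat$, where
$$f=\partial_z^2\phi+(\partial_y-tU'\partial_z)^2\phi.$$
Also $\Delta\mathcal E(\psi)=\mathcal R(\phi)^\flat$ and $\mathcal E(\psi)_0=\mathcal R_0(\phi)$, where
$$\mathcal R(\phi)=\partial_tf-U''\phi_z+\{\phi,f\},\qquad\mathcal R_0(\phi)=\partial_t\langle\phi\rangle+\langle\phi_z(\phi_y-tU'\phi_z)\rangle .$$
In particular $\langle\mathcal R\rangle=\partial_y^2\mathcal R_0$.

In both geometries we regard functions supported in $\{y\in K\}$ as $2\pi$-periodic in $y$. With $\zeta=(l,\eta)$ the Fourier variable, put
$$|g|_\rho=\sum_\zeta(1+|\zeta|)e^{\rho|\zeta|^s}|\hat g(\zeta)| .$$
This is an algebra norm, and $|F|_1<\infty$. After multiplication by a cutoff of Gevrey order less than $a_0$ that equals $1$ near $K$, the coefficients $U'$, $U''$ and $U'^{-2}$ also have finite norm $|\cdot|_1$.

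**Lemma 3.1.** *There is a smooth real function $\phi^a(t,z,y)$, defined for $t\ge1$ and supported in $\{y\in K\}$, such that*
$$|\phi^a-t^{-2}\phi^{(0)}|_{1/2}\le Ct^{-3},\qquad|\partial_t\phi^a|_{1/2}\le C,\qquad|\mathcal R(\phi^a)|_{1/4}+|\mathcal R_0(\phi^a)|_{1/4}\le Ce^{-ct^s}.$$
*Here $\phi^{(0)}$ is independent of $t$, $|\phi^{(0)}|_{1/2}<\infty$, and $U'^2\partial_z^2\phi^{(0)}=F$.*

*Proof.* We first solve $\mathcal R=\mathcal R_0=0$ in formal series
$$\phi=\sum_{n\ge0}\phi^{(n)}t^{-n-2},\qquad f=\sum_{n\ge0}f^{(n)}t^{-n},\qquad f^{(0)}=F.$$
With terms of negative index set to zero, the equations are
$$nf^{(n)}=-U''\phi^{(n-1)}_z+\sum_{i+j=n-1}\{\phi^{(i)},f^{(j)}\},\tag{3.1}$$
$$f^{(n)}=U'^2\phi^{(n)}_{zz}-(2U'\partial_y+U'')\phi^{(n-1)}_z+\Delta\phi^{(n-2)},\tag{3.2}$$
$$(n+2)\langle\phi^{(n)}\rangle=\sum_{i+j=n-1}\langle\phi^{(i)}_z\phi^{(j)}_y\rangle-U'\sum_{i+j=n}\langle\phi^{(i)}_z\phi^{(j)}_z\rangle.\tag{3.3}$$
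For $n\ge1$, equation (3.1) defines the nonzero $z$-modes of $f^{(n)}$. For $n\ge0$, equation (3.2) then defines $\langle f^{(n)}\rangle$ and the nonzero modes of $\phi^{(n)}$, and (3.3) defines $\langle\phi^{(n)}\rangle$. The average of (3.1) holds because $\langle\mathcal R\rangle=\partial_y^2\mathcal R_0$. All these operations are local in $y$, so the support is preserved.

Let $|g|_{(n)}=\sup_{0\le\rho<1}(1-\rho)^{n/s}|g|_\rho$. These norms decrease with $n$, and $|gh|_{(i+j)}\le|g|_{(i)}|h|_{(j)}$. For first-order derivatives,
$$|\partial g|_{(n+1)}\le C(n+1)^{1/s}|g|_{(n)},\qquad|\partial g\,\partial h|_{(n+1)}\le C(n+1)^{1/s}|g|_{(i)}|h|_{(n-i)} .$$
Both follow from $1+|\zeta|\le C(\rho'-\rho)^{-1/s}e^{(\rho'-\rho)|\zeta|^s}$ with $\rho'=\rho+\frac{1-\rho}{n+2}$.

Set
$$b_n=n!^{-1/s}\big(|\phi^{(n)}|_{(n)}+|\phi_z^{(n)}|_{(n)}+|f^{(n)}|_{(n)}\big).$$
Equations (3.1) and (3.2) bound $f^{(n)}$ and $\phi_z^{(n)}$ by terms of lower index. Insert that bound in the terms of (3.3) with $i=0$ or $j=0$. Since $i!\,j!\le(i+j)!$, we get for $n\ge1$
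$$b_n\le C\Big(b_{n-1}+b_{n-2}+\sum_{i+j=n-1}b_ib_j+\sum_{i+j=n,\ i,j\ge1}b_ib_j\Big).$$
So $\sum_{n\ge1}b_nX^n$ is majorized by the solution $\mathsf b(X)$, with $\mathsf b(0)=0$, of
$$\mathsf b=C\big((X+X^2)(b_0+\mathsf b)+X(b_0+\mathsf b)^2+\mathsf b^2\big).$$
This solution is analytic near $0$ by the implicit function theorem. Hence $|\phi^{(n)}|_{1/2}\le(C_0n^{1/s})^n$ for $n\ge1$, with some $C_0\ge1$.

Let $\tau_n=4C_0n^{1/s}$, so that $|\phi^{(n)}|_{1/2}\,t^{-n}\le4^{-n}$ for $t\ge\tau_n$. Take a smooth $\theta$ with $\theta=0$ on $(-\infty,1]$ and $\theta=1$ on $[2,\infty)$, and define
$$\phi^a=t^{-2}\phi^{(0)}+\sum_{n\ge1}\theta(t/\tau_n)\,t^{-n-2}\phi^{(n)} .$$
The first two estimates follow at once.

For large $t$, let $N$ be maximal with $2\tau_N\le t$, so that $N\ge ct^s$. At time $t$, the function $\phi^a$ differs from the formal series truncated at index $N$ by $O(4^{-N})$ in $|\cdot|_{1/2}$, and so does its time derivative. In the residuals of the truncated series, all terms of total index less than $N-3$ cancel. There remain $O(N^2)$ linear and bilinear terms, each of size $O(t^C4^{-N})$ in $|\cdot|_{1/4}$. This proves the last estimate. ∎

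We write $\psi^a=(\phi^a)^\flat$ and $u^a=\mathbf U+\nabla^\perp\psi^a$. This field has all the asymptotic properties stated in Theorem A. It also satisfies $\|u^a\|_{W^{1,\infty}}\le C$ and $\|u^a\|_{H^j}\le C_jt^j$.

## 4. Weighted norms in the complex domain

In Sections 4–6, $T$ is large and constants do not depend on $T$. Set
$$T_-=T^{1-\beta},\qquad I=[T_-,2T],\qquad\nu=T^{-\beta},\qquad\sigma_*=T^{-2/3},\qquad\Lambda=T^{8/9}.$$
We always take $t\in I$ and $\sigma\in[\sigma_*/4,\sigma_*]$. Note that $T\sigma\to\infty$ and $T\sigma^2\to0$.

Choose smooth cutoffs $\chi,\chi_1:J\to[0,1]$ vanishing near the walls, with $\chi=1$ near $K$ and $\chi_1=1$ on $\operatorname{supp}\chi$. Choose them so that $|U'|\ge2b>0$ on $\operatorname{supp}\chi_1$. In the channel, extend them by zero.

For complex $y=p+iq$, let $d(y)$ be the distance from $y$ to $J$. On the circle, $d(y)=|q|$. Define
$$\mathcal D_\sigma=\{y:\ d(y)\le\sigma/b,\ \ |\operatorname{Im}U(y)|\le\sigma\}.$$
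We have $\operatorname{Im}U=qU'(p)+O(q^3)$. So the second constraint is inactive where $|U'|\le3b/4$, and elsewhere the implicit function theorem applies. Thus $\mathcal D_\sigma=\{d\le\sigma/b,\ |q|\le h(p)\}$, where $h\asymp\sigma$ has Lipschitz constant $O(\sigma)$.

On $\mathcal D_\sigma$ define
$$\Phi_l(y)=\chi(p)\,l\operatorname{Im}U(y)-(1-\chi(p))\,|l|\sigma,\qquad w_l(t,y)=\exp\big(t\Phi_l(y)+2|l|d(y)-T\sigma^2|l|\big).$$
Then $-|l|\sigma\le\Phi_l\le l\operatorname{Im}U$. In particular
$$w_l(t,y)\ge\underline w_l(t):=e^{-|l|(t\sigma+T\sigma^2)}.$$
The norms are
$$|g|_{l,t}=\sup_{\mathcal D_\sigma}\frac{|g|}{w_l(t,\cdot)},\qquad\|g\|_\sigma=\sum_l\,\sup_{t\in I}\,|g_l(t)|_{l,t}.$$
They will only be applied to trigonometric polynomials in $x$ whose coefficients are holomorphic in a fixed complex neighbourhood of $J$. All operations below preserve this class, so all the norms are finite.

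Let $\Gamma\subset\mathcal D_\sigma$ be the graph $q=\chi_1(p)q_0(p)$, $p\in J$, where $q_0$ is the small solution of $\operatorname{Im}U(p+iq_0)=-\sigma$. This contour is $O(\sigma)$-close to $J$ in $C^1$. For $l>0$ we have $\Phi_l=-l\sigma$ on $\Gamma$. We treat $l\ge0$ below. Negative $l$ is symmetric, because $w_{-l}(t,\bar y)=w_l(t,y)$.

Finally, let $D=\partial_y+tU'\partial_x$. Then $Dg^\flat=(\partial_yg)^\flat$, and
$$\{f,g\}=f_x\,Dg-Df\,g_x.\tag{4.1}$$

**Lemma 4.1.**

(a) *The norm $\|\cdot\|_\sigma$ increases with $\sigma$, and $\|fg\|_\sigma\le\|f\|_\sigma\|g\|_\sigma$.*

(b) *If $\sigma_*/4\le\sigma-\delta<\sigma$, then $\|\partial_xg\|_{\sigma-\delta}+\|Dg\|_{\sigma-\delta}\le C\delta^{-1}\|g\|_\sigma$. If $\sigma\ge\sigma_*/2$, then $\sup_I\|g\|_{H^j}\le C_jT^{2j}\|g\|_\sigma$.*

(c) *If $t\le t'$, then $|e^{il(t'-t)U}g|_{l,t}\le|g|_{l,t'}$.*

(d) *For $l>0$,*
$$l^2|\Delta_l^{-1}g|_{l,t}+l\,|\Delta_l^{-1}\partial_yg|_{l,t}\le C|g|_{l,t},\tag{4.2}$$
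$$l\,|\Delta_l^{-1}g|_{l,t}\le C\sigma|g|_{l,t}+C\,\underline w_l(t)^{-1}\|g\|_{L^2(\Gamma)}.\tag{4.3}$$

(e) *For every stream function $\psi$ and every $l$,*
$$|(\nabla\psi)_l|_{l,t}\le C\big(\Lambda|\psi_l|_{l,t}+\Lambda^{-1}|\Delta_l\psi_l|_{l,t}\big).$$

*Proof.* (a) As $\sigma$ increases, the domain grows and the weight decreases. The function $\log w_l$ is a linear function of $l$ plus a nonpositive multiple of $|l|$, since $2d\le T\sigma^2$. Hence $w_lw_{l'}\le w_{l+l'}$.

(b) Lowering $\sigma$ by $\delta$ multiplies $w_l$ by at least $e^{|l|T\sigma\delta}\ge e^{|l|\delta}$. This gives the bound for $\partial_x$.

Next, $(Dg)_l=e^{-iltU}\partial_y(e^{iltU}g_l)$. For $l\ge0$ we have $|e^{iltU}|w_l=e^{-l\vartheta_\sigma}$, where
$$\vartheta_\sigma=t(1-\chi)(\sigma+\operatorname{Im}U)-2d+T\sigma^2 .$$
Let $y\in\mathcal D_{\sigma-\delta}$ and $|y'-y|\le c\delta$, with $c$ small. Then $y'\in\mathcal D_\sigma$ and
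$$\sigma+\operatorname{Im}U(y')\ge\sigma-\delta+\operatorname{Im}U(y)\in[0,2\sigma].$$
It follows that
$$\vartheta_\sigma(y')-\vartheta_{\sigma-\delta}(y)\ge T\sigma\delta-Cc\,T\sigma\delta-2c\delta\ge0 .$$
Cauchy's estimate on the disc $|y'-y|\le c\delta$ gives the bound for $D$. The Sobolev bound follows by iteration, because $\partial_y=D-tU'\partial_x$ and $w_l\le1$ on $J$.

(c) This is the inequality $\Phi_l\le l\operatorname{Im}U$.

(d) Let $y_\pm=\pm\infty$ for the circle, with functions lifted periodically. For the interval let $y_-=0$ and $y_+=1$. Define
$$I_\pm g(y)=\pm\int_y^{y_\pm}e^{\pm l(y-y')}g(y')\,dy' .$$
We integrate along a path with two parts: a straight segment of length $O(\sigma)$ from $y$ to $\Gamma$, and then $\Gamma$ up to $y_\pm$. We claim that the segment can be chosen so that, with $\ell$ the arclength from $y$ to $y'$,
$$|e^{\pm l(y-y')}|\,w_l(t,y')\le e^{-cl\ell}\,w_l(t,y).\tag{4.4}$$

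Suppose first that $y$ lies in a small fixed neighbourhood of a wall, where $\chi_1=0$. Take the segment to the nearest point of $J$. Along it $\Phi_l$ is constant and $d$ decreases at unit rate. So the weight gains $e^{-2l\ell}$, while the exponential loses at most $e^{l\ell}$.

Otherwise, take the segment of slope $\pm\frac1{10}$ that heads toward $\Gamma$ and toward $y_\pm$. It stays in $\mathcal D_\sigma$, because the boundary has slope $O(\sigma)$. Over $\operatorname{supp}\chi$, the function $\operatorname{Im}U$ decreases along this segment at a rate bounded below. We have $\Phi_l=l[\chi(\operatorname{Im}U+\sigma)-\sigma]$. Also $|\chi'|\le C\sqrt\chi$, since $\chi$ is smooth and nonnegative. So the growth of $t\Phi_l$ per unit of horizontal distance is at most
$$tl\,(-c\chi+C\sigma\sqrt\chi)\le Cl\,t\sigma^2=o(l).$$
The term $2ld$ grows at rate at most $l/5$, and the exponential decays at rate $l$.

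On $\Gamma$, the function $\Phi_l$ is constant and $d$ varies at rate $O(\sigma)$. This proves (4.4).

From (4.4) we get $|I_\pm g|_{l,t}\le Cl^{-1}|g|_{l,t}$. Estimating instead the first part of the path by its length, and the second by Cauchy–Schwarz, we get
$$|I_\pm g|_{l,t}\le C\sigma|g|_{l,t}+C\underline w_l^{-1}\|g\|_{L^2(\Gamma)}.$$
On the circle,
$$\Delta_l^{-1}g=-\tfrac1{2l}(I_+g+I_-g),\qquad\Delta_l^{-1}\partial_yg=-\tfrac12(I_+g-I_-g),\tag{4.5}$$
and (d) follows.

On the interval, we subtract from each expression in (4.5) the combination of $e^{-ly}$ and $e^{-l(1-y)}$ with the same wall values. Since $l\ge k$, its coefficients are bounded by a constant times those values. At the walls $w_l=\underline w_l$, and everywhere
$$\underline w_l\max\big(|e^{-ly}|,|e^{-l(1-y)}|\big)\le\underline w_le^{ld}\le w_l.$$
So the correction obeys the same bounds.

(e) Let $\mu=\Lambda+l$. Follow one of the paths above for arclength $1/\mu$, ending at $y_1$. In the channel, use the path toward the farther wall. Then $|y_1-y|\ge c/\mu$, and by (4.4) the weight along this arc is at most $Cw_l(t,y)$. (For $l=0$ the weight is $1$.) Taylor's formula gives
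$$|\psi_l'|_{l,t}\le C\mu|\psi_l|_{l,t}+C\mu^{-1}|\psi_l''|_{l,t}\le C\mu|\psi_l|_{l,t}+C\Lambda^{-1}|\Delta_l\psi_l|_{l,t}.$$
Now use $l\le\Lambda+l^2/\Lambda$ and (4.2). ∎

For stream functions we use the norm
$$[\psi]_\sigma=\|e^{\nu t}\Delta\psi\|_\sigma+\Lambda^2\|e^{\nu t}\psi\|_\sigma .$$
Part (e) gives the first estimate below. The second follows from (2.1), (4.2) and (a):
$$\|e^{\nu t}\nabla\psi\|_\sigma\le C\Lambda^{-1}[\psi]_\sigma,\qquad\|B(\psi,\tilde\psi)\|_\sigma\le C\|\nabla\psi\|_\sigma\|\nabla\tilde\psi\|_\sigma.\tag{4.6}$$

## 5. The linear estimate

For a stream function $P$, let $\psi=\mathcal SP$ be the solution of
$$\partial_t\psi+A\psi=P\ \text{ on }I,\qquad\psi(2T)=0.$$
For each mode this is a linear differential equation with bounded generator on a space of holomorphic functions. The solution is again a stream function.

**Lemma 5.1.** $[\mathcal SP]_\sigma\le C\nu^{-m_1}[P]_\sigma$.

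*Proof.* For $l=0$, integration in time gives the factor $\nu^{-1}$. Let $l>0$, and write $\lceil g\rceil=\sup_Ie^{\nu t}|g(t)|_{l,t}$. By (2.2),
$$(\partial_t+ilU)\Delta_l\psi_l=\Delta_lP_l+ilU''\psi_l=\Delta_lW,\qquad W:=P_l+il\Delta_l^{-1}(U''\psi_l).\tag{5.1}$$
With $E=e^{il(t'-t)U}$, Duhamel's formula gives
$$\psi_l(t)=-\int_t^{2T}\Delta_l^{-1}\big(E\,\Delta_lW(t')\big)\,dt'.$$
We rewrite the integrand as
$$\Delta_l^{-1}(E\Delta_lW)=EW-2\Delta_l^{-1}\partial_y(E_yW)+\Delta_l^{-1}(E_{yy}W).$$
By Lemma 4.1(c) and (4.2), its norm $|\cdot|_{l,t}$ is at most $C(1+t'-t)^2|W(t')|_{l,t'}$. Therefore
$$\lceil\psi_l\rceil\le C\nu^{-3}\big(\lceil P_l\rceil+\lceil l\Delta_l^{-1}(U''\psi_l)\rceil\big).\tag{5.2}$$
If $l\ge\nu^{-4}$, then by (4.2) the last term contributes at most $C\nu\lceil\psi_l\rceil$ and can be absorbed.

Suppose $l<\nu^{-4}$. Restrict the equation to $\Gamma$, parametrized by $p\in J$. It becomes
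$$\partial_t\psi_l+ilA_l^\Gamma\psi_l=P_l\quad\text{in }L^2(dp).$$
Here $A_l^\Gamma$ is given by the formula for $A_l$, with the integrals in (4.5) and the wall corrections taken along $\Gamma$. Since $\Gamma$ is $O(\sigma)$-close to $J$ in $C^1$, comparing kernels gives $\|A_l^\Gamma-A_l\|_{L^2\to L^2}\le Cl\sigma$.

Let
$$Z=\sup_Ie^{\nu t}\underline w_l(t)^{-1}\|\psi_l(t)\|_{L^2(\Gamma)}.$$
The weight here is a constant multiple of $e^{(\nu+l\sigma)t}$, and $w_l\le C\underline w_l$ on $\Gamma$ because $l\sigma\le1$. Duhamel's formula with the group of Lemma 2.1 gives
$$Z\le C\nu^{-5m'-1}\big(\lceil P_l\rceil+l^2\sigma Z\big).$$
Since $\nu^{-5m'-9}\sigma\to0$, we get $Z\le C\nu^{-5m'-1}\lceil P_l\rceil$. By (4.3), the last term in the bracket of (5.2) is at most $C\sigma\lceil\psi_l\rceil+CZ$, and $\nu^{-3}\sigma\to0$. So for every $l$,
$$\lceil\psi_l\rceil\le C\nu^{-m_1}\lceil P_l\rceil.$$

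Finally, (5.1) and Lemma 4.1(c),(e) give
$$\lceil\Delta_l\psi_l\rceil\le C\nu^{-1}\big(\lceil\Delta_lP_l\rceil+\Lambda\lceil\psi_l\rceil+\Lambda^{-1}\lceil\Delta_l\psi_l\rceil\big).$$
Since $\nu\Lambda\to\infty$, the last term can be absorbed, and $\nu^{-1}\Lambda\le\Lambda^2$. Summing over $l$ completes the proof. ∎

## 6. Correction on one time window

Smooth solutions of the two-dimensional Euler equations exist for all time. For $\tau\ge1$, let $u^\tau$ be the solution with $u^\tau(\tau)=u^a(\tau)$.

**Proposition 6.1.** *For all large $T$, all $t\in[T_-,T]$ and all $j$,*
$$\|u^T(t)-u^a(t)\|_{H^j}\le C_je^{-cT_-^s},\qquad\|u^{2T}(t)-u^T(t)\|_{H^j}\le C_je^{-cT^s}.$$

We need a standard stability estimate, in which the exponential rate depends only on the Lipschitz norm.

**Lemma 6.2.** *On $[t_0,t_1]$, let $v$ be a smooth solution of the Euler equations with force $g$, and let $u$ be a smooth unforced solution. Suppose that $L\ge1$ and*
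$$\sup_t\|v\|_{W^{1,\infty}}\le L,\qquad\|(u-v)(t_1)\|_2+\int_{t_0}^{t_1}\|g\|_2\,dt\le\varepsilon,\qquad\sup_t\|v\|_{H^{2j}}+\|u(t_1)\|_{H^{2j}}\le M_j .$$
*Put $\varepsilon_j=C_j(\varepsilon M_j)^{1/2}e^{C_jL(t_1-t_0)}$, with suitable constants $C_j$ depending only on $j$ and the domain. If $\varepsilon_3\le1$, then $\sup_t\|u-v\|_{H^j}\le\varepsilon_j$ for all $j$.*

*Proof.* The energy estimate gives $\|u-v\|_2\le\varepsilon e^{CL(t_1-t_0)}$. The usual Sobolev estimate is $|\frac d{dt}\|u\|_{H^{2j}}|\le C_j\|u\|_{W^{1,\infty}}\|u\|_{H^{2j}}$. Going backward from $t_1$, as long as $\|u-v\|_{W^{1,\infty}}\le1$, it gives $\|u\|_{H^{2j}}\le M_je^{C_jL(t_1-t_0)}$. Interpolation between $L^2$ and $H^{2j}$ proves the stated bound on that time interval. If $C_3$ is chosen large enough, the case $j=3$ and Sobolev embedding give $\|u-v\|_{W^{1,\infty}}\le\frac12$ there. By continuity, the interval is all of $[t_0,t_1]$. ∎

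**Proof of Proposition 6.1.**

*Step 1: analytic smoothing.* Let $g(z,y)$ be supported in $\{y\in K\}$. Define $\mathcal Mg$ by discarding the modes $|l|>T^2$ and convolving in $y\in\mathbb R$ with the entire function
$$\kappa(y)=e^{-T^4y^2}\,\frac{\sin(T^4y)}{\pi y}.$$
In the channel, also subtract the function, linear in $y$, with the same wall values.

The multiplier $\hat\kappa$ is the convolution of $1_{[-T^4,T^4]}$ with a Gaussian probability density of variance $2T^4$. Hence $0\le\hat\kappa\le1$, and
$$1-\hat\kappa(\eta)\le2e^{-T^4/16}\ \text{ for }|\eta|\le T^4/2,\qquad\hat\kappa(\eta)\le2e^{-|\eta|/8}\ \text{ for }|\eta|\ge2T^4 .$$
At points of $\mathcal D_\sigma$ where $\chi(p)\ne1$, the distance from $p$ to $K$ is bounded below. There the Gaussian factor makes the convolution and its derivatives $O(e^{-cT^4})|g|_{1/4}$. In particular the wall correction has this size. Since $2s>3/2$, we obtain
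$$\|\mathcal Mg-g\|_{H^j}\le C_je^{-2T^{3/2}}|g|_{1/4}.\tag{6.1}$$

We also claim that, for time-dependent $g$,
$$\|(\partial^\alpha\mathcal Mg)^\flat\|_{\sigma_*}\le C_\alpha\sup_{t\in I}|g(t)|_{1/4}.\tag{6.2}$$
For $|l|\le T^2$ we have $|e^{-iltU}|/w_l\le e^{CT^3}$. So the region $\chi\ne1$ and the wall correction contribute a negligible amount. Where $\chi=1$,
$$|e^{-iltU}|/w_l\le e^{T\sigma^2|l|}\le e^{|l|^s/16}.$$
Moreover $\hat\kappa(\eta)e^{\sigma|\eta|/b}\le2e^{|\eta|^s/16}$ for all $\eta$, because $4(1-s)<2/3$. Since $|\hat g(\zeta)|\le e^{-|\zeta|^s/4}|g|_{1/4}$, summing the Fourier series gives (6.2).

Put $\psi^*=(\mathcal M\phi^a)^\flat$. Applying (6.2) to $t^2\phi^a$, we obtain, for $X\in\{\partial_x,D\}$,
$$\|\nabla\psi^*\|_{\sigma_*}\le CT_-^{-1},\qquad\|X\psi^*\|_{\sigma_*}\le CT_-^{-2},\qquad\|X\Delta\psi^*\|_{\sigma_*}\le C.\tag{6.3}$$
Define a stream function $P$ by
$$P_l=\Delta_l^{-1}\big((\mathcal M\mathcal R(\phi^a))^\flat\big)_l\quad(l\ne0),\qquad P_0=\mathcal M\mathcal R_0(\phi^a).$$
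Without $\mathcal M$, these formulas give exactly $\mathcal E(\psi^a)$. The operator $\mathcal M$ commutes with $\partial_t$, and the shear $\flat$ costs only powers of $T$ in Sobolev norms. So (6.1) gives, on $I$,
$$\|\psi^*-\psi^a\|_{H^j}+\|\mathcal E(\psi^*)-P\|_{H^j}\le C_je^{-T^{3/2}}.\tag{6.4}$$
On $I$ we have $\nu t\le2T^{-\beta/2}t^s$. Hence Lemma 3.1, (6.2) and (4.2) give
$$[P]_{\sigma_*}\le e^{-cT_-^s},\qquad[1_{t>T}P]_{\sigma_*}\le e^{-cT^s}.\tag{6.5}$$

*Step 2: the nonlinear terms.* Let $N=\lceil T\rceil$ and $\delta=\sigma_*/(2N)$, so that $\delta^{-1}\le CT^{5/3}$. Let $r,\tilde r$ be stream functions. The Reynolds stress estimate (4.6) and (6.3) give
$$\Lambda^2\|e^{\nu t}B(\psi^*,r)\|_\sigma\le C\Lambda T_-^{-1}[r]_\sigma=CT^{-1/9+\beta}[r]_\sigma .$$
For the vorticity we use the bracket form
$$2\Delta B(\psi^*,r)=\{\psi^*,\Delta r\}+\{r,\Delta\psi^*\}.$$
By (4.1), (6.3) and Lemma 4.1(b),
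$$\|e^{\nu t}\Delta B(\psi^*,r)\|_{\sigma-\delta}\le C\delta^{-1}(T_-^{-2}+\Lambda^{-2})[r]_\sigma\le CT^{-1/9}[r]_\sigma .$$
The same two arguments give
$$[B(r,\tilde r)]_{\sigma-\delta}\le C(1+\delta^{-2}\Lambda^{-2})[r]_\sigma[\tilde r]_\sigma\le CT^2[r]_\sigma[\tilde r]_\sigma .$$

Put $\mathcal N(r)=2B(\psi^*,r)+B(r,r)$, and suppose $[r]_\sigma,[\tilde r]_\sigma\le T^{-3}$. We have $\nu^{-m_1}T^{\beta}=T^{1/100}$ and $\frac19-\frac1{100}>\frac1{10}$. So Lemma 5.1 gives, for large $T$,
$$[\mathcal N(r)-\mathcal N(\tilde r)]_{\sigma-\delta}+[\mathcal S\mathcal N(r)-\mathcal S\mathcal N(\tilde r)]_{\sigma-\delta}\le T^{-1/10}[r-\tilde r]_\sigma.\tag{6.6}$$

*Step 3: a finite iteration.* For $\tau\in\{T,2T\}$, define
$$r_0^\tau=0,\qquad r_{n+1}^\tau=-\mathcal S\big(1_{t\le\tau}P+\mathcal N(r_n^\tau)\big).$$
Here the subscript counts iterations. The iterates are real and vanish for $t\ge\tau$.

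Let $\sigma_n=\sigma_*-n\delta$, so that $\sigma_N=\sigma_*/2$. By (6.5), (6.6) and induction, for $0\le n<N$,
$$[r_{n+1}^\tau-r_n^\tau]_{\sigma_n}\le T^{-n/10}e^{-cT_-^s},\qquad[r^\tau_{n+1}]_{\sigma_n}\le2e^{-cT_-^s}\le T^{-3}.\tag{6.7}$$
The two sources differ by $1_{t>T}P$. So the same induction gives
$$[r^{2T}_{n+1}-r^T_{n+1}]_{\sigma_n}\le2\,[\mathcal S(1_{t>T}P)]_{\sigma_*}\le e^{-cT^s}.\tag{6.8}$$

Set $\Psi^\tau=\psi^*+r_N^\tau$. On $[T_-,\tau]$,
$$\mathcal E(\Psi^\tau)=\big(\mathcal E(\psi^*)-P\big)+\mathcal N(r^\tau_N)-\mathcal N(r^\tau_{N-1}).$$
By (6.4), (6.6), (6.7) and Lemma 4.1(b), we get $\|\mathcal E(\Psi^\tau)\|_{H^1}\le T^{-T/20}$ there.

*Step 4: comparison with exact solutions.* Let $v^\tau=\mathbf U+\nabla^\perp\Psi^\tau$. By (6.4), (6.7), (6.8) and Lemma 4.1(b),
$$\|v^\tau-u^a\|_{H^j}\le C_je^{-cT_-^s},\qquad\|v^{2T}-v^T\|_{H^j}\le C_je^{-cT^s}\qquad\text{on }I.\tag{6.9}$$
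Also $\|v^\tau(\tau)-u^\tau(\tau)\|_2\le Ce^{-T^{3/2}}$, since $r_N^\tau(\tau)=0$.

Apply Lemma 6.2 on $[T_-,\tau]$ with $L=C$, $M_j=C_jT^{2j}$ and $\varepsilon=T^{-T/21}$. This $\varepsilon$ is smaller than any exponential in $T$, so $\|u^\tau-v^\tau\|_{H^j}\le C_je^{-T}$. Together with (6.9), this proves the proposition. ∎

## 7. Proofs of the theorems

**Proof of Theorem A.** Let $T_n=2^nT_0$ and $S_n=T_n^{1-\beta}$, with $T_0$ large. Put $L=1+\sup_{t\ge1}\|u^a(t)\|_{W^{1,\infty}}$, which does not depend on $T_0$. We prove by induction that, on $[S_0,T_n]$,
$$\|u^{T_n}\|_{W^{1,\infty}}\le L,\qquad\|u^{T_{n+1}}-u^{T_n}\|_{H^j}\le C_je^{-cT_n^s},\tag{7.1}$$
with constants independent of $n$ and $T_0$.

Assume the second bound holds for all indices less than $n$. Given $t\in[S_0,T_n]$, let $i\ge0$ be minimal with $t\le T_i$. Then $t\in[S_i,T_i]$. By Proposition 6.1 and telescoping,
$$\|u^{T_n}(t)-u^a(t)\|_{H^j}\le C_je^{-cS_i^s}+\sum_{i\le i'<n}C_je^{-cT_{i'}^s}\le C_j'e^{-cS_i^s}.\tag{7.2}$$
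For $j=3$ and $T_0$ large, this gives the first bound in (7.1).

On $[S_n,T_n]$, the second bound is Proposition 6.1. On $[S_0,S_n]$, the Lipschitz bound just proved gives $\|u^{T_n}\|_{H^{2j}}\le C_jT_n^{2j}e^{C_jLS_n}$. Apply Lemma 6.2 on this interval, with $v=u^{T_n}$, $u=u^{T_{n+1}}$ and $\varepsilon=Ce^{-cT_n^s}$. The resulting bound is
$$C_jT_n^{j}\exp\big(-\tfrac c2T_n^s+C_jLT_n^{1-\beta}\big).$$
Since $s>1-\beta$, this is at most $1$ for $j=3$ and $T_0$ large, so the lemma applies. It gives the second bound in (7.1). The constants come only from Proposition 6.1 and $L$, so they do not deteriorate with $n$.

Thus $u^{T_n}$ converges in every $H^j$, locally uniformly on $[S_0,\infty)$, to a smooth Euler solution $u$. This solution extends to all times. Since $s(1-\beta)>\frac12$, (7.2) gives
$$\|u(t)-u^a(t)\|_{H^j}\le C_je^{-\sqrt t}\qquad(t\ge1).$$
Composition with the shear costs at most a factor $C_jt^j$ in $H^j$. So all the asserted asymptotics pass from $u^a$ to $u$. ∎

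**Proof of Theorem C.** Choose an integer $n$ with $nk\ge k_0(U)$. Choose a nonzero profile $F$, allowed in Theorem A for the pair $(U,nk)$, with $\|F\|_\infty\le\eta/2$. By Proposition B and Theorem A, there is a smooth solution $v$ with final profile $F$. It is also a solution with period $2\pi/k$.

Since $v(t)\to\mathbf U$ in $L^2$, the conserved energy and momentum of $v$ equal those of $\mathbf U$. Fix $t_*$ so large that $v_2(t_*)\ne0$ and $\|\nabla(v(t)-\mathbf U)\|_\infty\le\eta$ for $t\ge t_*$. Put $\delta=\|v_2(t_*)\|_2$.

Given $\varepsilon$, let $t_\varepsilon=t_*+C/\varepsilon$, so that $\|v(t_\varepsilon)-\mathbf U\|_\infty\le\varepsilon$. Define
$$u(t,x,y)=(v_1,-v_2)(t_\varepsilon-t,\,-x,\,y).$$
This transformation combines a reflection with time reversal. It preserves the Euler equations and fixes $\mathbf U$. So $u(0)$ has the required properties, and $\|u_2(C/\varepsilon)\|_2=\delta$. ∎
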